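\documentclass[11pt]{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}

\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\CP}{\mathbb{CP}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\ev}{\operatorname{ev}}

\begin{document}

\title{Contact circle actions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that a circle action without fixed points on a closed manifold
preserves an overtwisted contact structure in every homotopy class of
invariant almost contact structures. Fixed points, in contrast, are
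rigid: holomorphic spheres constrain the fixed sets of semifree contact
circle actions, whether the structure is tight or overtwisted. As an
application we find, in every odd dimension at least seven, an almost
contact circle action that preserves no contact structure.
\end{abstract}

\maketitle

\section{Introduction}

This paper asks which smooth circle actions preserve a contact
structure. We prove that the answer is purely topological for actions
without fixed points, and that it is not for actions with fixed points.

An {\bf almost contact structure} on a manifold $M$ of dimension $2n+1$
is a pair $(\alpha,\omega)$ of a 1-form and a 2-form with
$\alpha\wedge\omega^n$ nowhere zero. A contact form $\alpha$ gives the
pair $(\alpha,d\alpha)$. Eliashberg \cite{El} in dimension three, and
Borman, Eliashberg and Murphy \cite{BEM} in general, singled out the
class of {\bf overtwisted} contact structures. They proved that on a
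closed connected manifold each homotopy class of almost contact
structures contains exactly one overtwisted structure up to isotopy.

Below, $M$ is closed and connected, $n\geq1$, and contact structures
are co-oriented unless we say otherwise. The circle $S^1=\R/\Z$ acts
effectively on $M$, with generating vector field $X$. The action is
{\bf semifree} if it is free away from its fixed set. An invariant
contact structure is the kernel of an invariant form $\alpha$, and the
function $f=\alpha(X)$ is the {\bf moment map}.

Lerman \cite{Le} combined his contact cuts with Eliashberg's theorem to
find infinitely many non-conjugate 2-tori in the contactomorphism group
of an overtwisted 3-sphere. Smoothly these are all the linear torus, and
they differ in how often the moment map oscillates. This suggests that
the flexibility of overtwisted structures might survive in the presence
of a symmetry. For circle actions on 3-manifolds, invariant contact
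structures were constructed and classified by Lutz \cite{Lu} and by
Kamishima and Tsuboi \cite{KT}. In higher dimensions Ding and Geiges
\cite{DG} reduced the case of free actions to the existence of convex
hypersurfaces in the sense of Giroux \cite{Gi}, and Honda and Huang
\cite{HH} proved that these exist in abundance. For actions that are not
free we know of no earlier general existence theorem above dimension
three. We prove two results.
\begin{enumerate}
\item If the action has no fixed points, then every invariant almost
contact structure is homotopic, through invariant ones, to an invariant
overtwisted contact structure (Theorem~\ref{flex}). The dimension and
the finite stabilizers are arbitrary.
\item For a semifree contact action, a local extremum of the moment map
along a fixed component of codimension at least four is a global
extremum. Moreover, the fixed components with two weights of the same
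sign satisfy homological relations that fail for almost contact actions
(Theorem~\ref{rigid}).
\end{enumerate}
The second result assumes neither tightness nor fillability. It implies
that the diagonal rotation of $S^1\times S^2\times S^2\times S^2$
preserves no contact structure, although it preserves an almost contact
structure (Theorem~\ref{none}). Thus the existence theorem of \cite{BEM}
has no equivariant version for general circle actions.

For (1) we apply the plugs of Honda and Huang one stratum at a time. For
(2) we work on $\{f>0\}/S^1$, the orbit space of the open part of
Lerman's cut. This symplectic manifold has no concave end, whatever the
contact structure. We can therefore follow holomorphic spheres across
it, as in the work of Gromov \cite{Gr} and in McDuff's proof that a
filling of the standard sphere has connected boundary \cite{Mc}.

\section{Circle actions}

\subsection{Invariant forms}

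Until the end of \S\ref{sec:flex} the action has no fixed points. Then
$B=M/S^1$ is a closed orbifold of dimension $2n$, and forms on $B$ are
basic forms on $M$. Fix an invariant 1-form $\theta$ with $\theta(X)=1$.
An invariant pair $(\alpha,\omega)$ can be written uniquely as
$\alpha=\beta+u\theta$, $\omega=\sigma+\gamma\wedge\theta$, with
$\beta,\sigma,u,\gamma$ basic. We have
$\alpha\wedge\omega^n=V\wedge\theta$, where
\begin{equation}\label{V}
V=u\,\sigma^n+n\,\beta\wedge\gamma\wedge\sigma^{n-1}.
\end{equation}
We call $q=(\beta,\sigma,u,\gamma)$ a {\bf formal structure} if $V$ is
nowhere zero, and we then orient $B$ by $V$. So formal structures on $B$
are the invariant almost contact structures on $M$. We say that $q$ is
{\bf exact} where $\sigma=d\beta$. The following rescaling comes from
\cite{DG}.

\begin{proposition}\label{scale}
Suppose $(\beta,d\beta,u,du)$ is a formal structure on $B$. Then for
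small $\epsilon>0$ the form $\beta+\epsilon u\theta$ is an invariant
contact form in the corresponding invariant homotopy class.
\end{proposition}

\begin{proof}
This form and its differential give the quadruple
$(\beta,\,d\beta+\epsilon u\,d\theta,\,\epsilon u,\,\epsilon\,du)$.
Since $V$ is linear in $(u,\gamma)$, we may cancel $\epsilon$ from the
last two entries. What is left is close to $(\beta,d\beta,u,du)$.
\end{proof}

Given a 1-form $\beta$ and a positive volume form $\Omega$, define a
function $h$ and the {\bf characteristic field} $Z$ by
$$
(d\beta)^n=h\,\Omega,\qquad
\iota(Z)\Omega=n\,\beta\wedge(d\beta)^{n-1}.
$$
For $\sigma=d\beta$ formula \eqref{V} becomes
\begin{equation}\label{VZ}
V=\bigl(hu-\gamma(Z)\bigr)\,\Omega .
\end{equation}
We call $\beta$ {\bf admissible} if $h$ and $Z$ have no common zero. In
that case the pairs $(u,\gamma)$ with $V>0$ form a nonempty convex set
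at each point. Hence a compactly supported path of admissible forms
lifts to a compactly supported homotopy of exact formal structures.

Where $h\neq0$ the form $d\beta$ is symplectic, and $Z$ is $h$ times the
Liouville field of $\beta$. A zero of $Z$ is {\bf positive} or
{\bf negative} according to the sign of $h$. Multiplying $\beta$ or
$\Omega$ by a positive function rescales $Z$, and preserves both
admissibility and the signs of the zeros.

\begin{proposition}\label{gromov}
Let $S$ be a manifold of dimension $2m\geq2$ with a formal structure
that is exact outside a compact set. Then a compactly supported homotopy
makes it exact everywhere.
\end{proposition}

\begin{proof}
The pair $(\beta+u\,dt,\ \sigma+\gamma\wedge dt)$ is an almost contact
structure along $S\times\{0\}\subset S\times\R$. Where $\sigma=d\beta$,
it agrees along $S\times\{0\}$ with the pair defined by the 1-form
$\beta+u\,dt+t(du-\gamma)$. Gromov's $h$-principle for contact forms
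holds, in its relative version, near a submanifold of positive
codimension \cite[Chapters 7 and 10]{EM}. Apply it to $S\times\{0\}$ and
restrict.
\end{proof}

The {\bf strata} of $B$ are the connected components of the sets of
orbits with a given stabilizer. They are finitely many manifolds, and
the frontier of each lies in strata of smaller dimension. In an orbifold
chart at a point of a stratum $S$ the tangent space splits as
$TS\oplus\nu$. The stabilizer acts trivially on $TS$ and has no nonzero
fixed vector in $\nu$. So along $S$ the forms $\beta,\gamma$ vanish on
$\nu$, and $\sigma=\sigma_S\oplus\sigma_\nu$. Since $V\neq0$, the form
$\sigma_\nu$ is nondegenerate. Thus $\dim S=2m$ is even, and
\begin{equation}\label{split}
V=\binom nm\,V_S\wedge\sigma_\nu^{\,n-m},
\end{equation}
where $V_S$ is the form \eqref{V} of the pullback $q_S$ of $q$ to $S$.
In particular $q_S$ is a formal structure. If $q$ is exact, and we use
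the volume forms $V$ and $V_S$, the same computation shows that $h$ and
$Z$ restrict to the corresponding objects on $S$.

\begin{proposition}\label{thicken}
Let $A\subset B$ be compact, and let $S$ be an open subset of a stratum,
disjoint from $A$, with $A\cup S$ compact. Suppose that $q$ is exact
near $A$, and that a compactly supported homotopy joins $q_S$ to an
exact structure $q_S'$. Then $q$ is homotopic, relative to a
neighborhood of $A$, to a structure that is exact near $A\cup S$ and
restricts to $q'_S$.
\end{proposition}

\begin{proof}
Keeping $\sigma_\nu$ fixed, we obtain by \eqref{split} a homotopy of $q$
at the points of $S$. Extend it to $B$, with support away from $A$. We
may then assume that $q_S=q'_S$. Now along $S$ the form
$\tau=\sigma-d\beta$ is a compactly supported section of
$\Lambda^2\nu^*$. Patch the local forms $\frac12\tau(v,dv)$, $v\in\nu$,
by a partition of unity. This gives a 1-form $\beta_1$ that vanishes
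near $A$ and at the points of $S$, and has $d\beta_1=\tau$ along $S$.
The quadruple $(\beta+\beta_1,\,d\beta+d\beta_1,\,u,\,\gamma)$ equals
$q$ along $S$ and near $A$. We interpolate linearly between the two in a
small neighborhood of $A\cup S$.
\end{proof}

\subsection{Characteristic flows}

By \eqref{VZ} and Proposition~\ref{scale} we need an admissible form for
which the inequality $hu-Zu>0$ has a solution. This is a question about
the flow of $Z$.

By a {\bf critical element} of $Z$ we mean one of the following: a
hyperbolic zero; a compact repelling invariant submanifold on which
$h>0$; a compact attracting invariant submanifold on which $h<0$. Its
sign is that of $h$. The last two kinds play the roles of a source and a
sink, and are used only to obtain overtwistedness.

\begin{definition}
Let $\beta$ be admissible near a compact $Z$-invariant set $A\subset B$.
We say that $A$ is {\bf ordered} if it contains a finite list of
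disjoint critical elements, with the positive ones listed first, such
that
\begin{enumerate}
\item every trajectory in $A$ either lies in a critical element, or runs
from one of them to a later one;
\item the stable manifolds of the positive elements and the unstable
manifolds of the negative elements, taken in $B$, lie in $A$.
\end{enumerate}
We write $K_+$ for the union of these stable manifolds and $K_-$ for the
union of these unstable manifolds. By (1) they are disjoint.
\end{definition}

\begin{lemma}\label{trap}
The set $K_-$ is compact. It has arbitrarily small forward invariant
open neighborhoods $U_-$ in which every forward trajectory converges to
a negative element. The same holds for $K_+$, with neighborhoods $U_+$,
after reversing time and signs.
\end{lemma}

\begin{proof}
We add the negative elements one by one, starting from the end of the
list. Suppose the statement holds for the union $K'$ of the unstable
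manifolds of the elements after $p$, and let $U'$ be a corresponding
neighborhood. If $p$ is attracting, there is nothing to do. Otherwise
$p$ is a hyperbolic zero. Every trajectory issuing from $p$ lies in $A$
and so converges to a later element. Hence a small sphere in the
unstable manifold $W^u(p)$ flows into $U'$ in bounded time. As $U'$ is
arbitrarily small, $K'\cup W^u(p)$ is compact. A trajectory that starts
near $p$ either converges to $p$, or stays close to $W^u(p)$ until it
enters $U'$. So we add to $U'$ the forward orbit of a small neighborhood
of $p$.
\end{proof}

On manifolds the next statement is a known convexity criterion; see
\cite{Gi,HH,Br}. The proof below works without change on an orbifold.

\begin{proposition}\label{convex}
If $\beta$ is admissible on $B$ and $B$ is ordered, then there is a
smooth function $u$ with $hu-Zu>0$.
\end{proposition}

\begin{proof}
Choose $U_\pm$ with disjoint closures. Choose functions
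$\chi_\pm\geq0$ with $\chi_++\chi_-=1$ and $\chi_\pm=0$ on $U_\mp$. Let
$\phi_t$ be the flow of $Z$, and put
$$
G^\pm_t=(\chi_\pm\circ\phi_t)\,
\exp\Bigl(-\int_0^t h\circ\phi_s\,ds\Bigr),\qquad
u=\int_0^TG_t^+\,dt-\int_{-T}^0G_t^-\,dt .
$$
Since $hG_t^\pm-ZG_t^\pm=-\partial_tG_t^\pm$, we get
$$
hu-Zu=1-G^+_T-G^-_{-T}.
$$

If $G_T^+(x)\neq0$, then the trajectory from $x$ to $\phi_T(x)$ avoids
$U_-$. The average of $h$ over all sufficiently long segments that avoid
$U_-$ is bounded below by a positive constant. Indeed, otherwise a limit
of time averages would be an invariant probability measure that vanishes
on $U_-$ and has $\int h\leq0$. But by Poincar\'e recurrence such a
measure is carried by the positive elements, where $h>0$. Therefore
$G_T^+\to0$ uniformly as $T\to\infty$. In the same way $G^-_{-T}\to0$.
\end{proof}

To produce ordered sets we use the plugs of Honda and Huang \cite{HH},
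in the form given by Eliashberg and Pancholi \cite{EP}. Let
$D\subset\R^{2m-1}$, $m\geq1$, be the closed unit ball with its standard
contact form $\alpha_0$. On the box $D\times[0,1]$ the form $\alpha_0$
is admissible, and its trajectories run from $(p,0)$ to $(p,1)$.

\begin{theorem}[\cite{HH,EP}]\label{plug}
For every $\delta>0$ there is a path of admissible forms on
$D\times[0,1]$, constant near the boundary, from $\alpha_0$ to a form
whose characteristic field has the following properties.
\begin{enumerate}
\item It has a Lyapunov function, its zeros are hyperbolic, and their
stable and unstable manifolds meet transversely.
\item A trajectory that enters at $(p,0)$, with
$\operatorname{dist}(p,\partial D)>\delta$, converges to a zero.
\item A trajectory that enters at $(p,0)$ and leaves at $(p',1)$ has
$|p-p'|<\delta$.
\end{enumerate}
\end{theorem}

In these references the path is induced by an isotopy of the box as a
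hypersurface in the contact manifold $D\times T^*[0,1]$. Note that near
a point where $Z\neq0$ any admissible form is a positive multiple of
$\alpha_0$ on such a box. Indeed, a local transversal to $Z$ is a
contact manifold, and the flow preserves $\ker\beta$.

\begin{proposition}\label{extend}
Let $A$ and $S$ be as in Proposition~\ref{thicken}. Suppose that $q$ is
exact near $A$ and that $A$ is ordered. Then after a homotopy of $q$,
relative to a neighborhood of $A$, the same is true of $A\cup S$.
\end{proposition}

\begin{proof}
If $S$ is a point, only Step 4 is needed. So let $\dim S=2m\geq2$. In
Steps 1--3 we change only $q_S$, by compactly supported homotopies.

{\em Step 1: the zeros.} Make $q_S$ exact by Proposition~\ref{gromov}.
We now have a flow on the compact set $A\cup S$. Every zero of $Z$ near
$A$ lies in $A$, so the zeros in $S$ form a compact set. After a small
perturbation of $\beta$ they are hyperbolic in $S$.

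Choose $U_\pm$ as in Lemma~\ref{trap}, with closures inside larger
disjoint neighborhoods of the same kind. Let
$C=(A\cup S)\smallsetminus(U_+\cup U_-)$, and let $I$ be the union of
the complete trajectories contained in $C$. The set $I$ is compact,
contains the zeros in $S$, and is disjoint from $\overline U_\pm$. It is
also disjoint from $A$, since every trajectory in $A$ comes from a
positive element or tends to a negative one. Fix a compact neighborhood
$N$ of $I$ in $S$, disjoint from $\overline U_\pm$.

{\em Step 2: the boxes.} We claim that there are finitely many disjoint
boxes $D_j\times[0,1]$ in the interior of $N$ such that every
nonconstant trajectory in $I$ meets the interior of some
$D_j\times\{0\}$.

By hyperbolicity, every such trajectory meets a fixed compact subset of
$I$ that contains no zero. Cover this subset by the interiors of
finitely many boxes, which may overlap. We treat these in turn,
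replacing each by disjoint transverse discs. The discs chosen so far
meet each flow segment of the next box in finitely many points. So
through some interior point of the segment there is a small contact
ball, lying in a level of the box (slightly enlarged), that misses them.
By compactness, the interiors of finitely many of these balls meet all
the segments. We move the balls slightly so that they lie in distinct
levels. At the end we thicken all the discs to disjoint boxes. This
proves the claim.

Let $O$ be a union of small open neighborhoods of the zeros in $S$, with
disjoint closures that lie in the interior of $N$ and miss the boxes. A
half-trajectory that stays in $O$ converges to a zero.

{\em Step 3: the plugs.} Insert in each box a plug from
Theorem~\ref{plug}. Allow also a perturbation of $\beta$, supported in
$N$ away from the boxes and from $O$, that changes $Z$ by less than
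$\delta$. We claim that if $\delta$ is small, then every half-trajectory
of the new field that stays in $C$ converges to a zero.

Suppose not, and take counterexamples $c_k$ with $\delta_k\to0$. By
property (1) of the plug, $c_k$ does not stay forever in a box. Replace
each passage through a box by the segment of the old flow with the same
entrance point, followed by a jump to the actual exit point. The result
is a curve $\bar c_k$ in $C$ of infinite duration. By (3) its jumps are
of size $O(\delta_k)$, and their number per unit time is bounded. Since
$c_k$ does not converge, $\bar c_k$ has a point outside $O$ with both a
past and a future of duration at least $k$. Take this point as the
origin of time. A subsequence then converges to a complete trajectory of
the old field that lies in $C$ and is not contained in $O$. This is a
nonconstant trajectory in $I$, so it crosses the interior of some
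$D_j\times\{0\}$. For large $k$ the curve $c_k$ therefore enters that
box at distance greater than $\delta_k$ from $\partial D_j$ and leaves
it again. This contradicts (2), and the claim follows.

Now every trajectory in $S$ converges in both directions to critical
elements. We check this for forward time. If the trajectory enters
$U_-$, we use Lemma~\ref{trap}. It cannot remain in $U_+$. For then its
limit set would meet a positive element of $A$, so it would enter
arbitrarily small backward invariant neighborhoods of $K_+$, and would
lie in $K_+\subset A$. Once outside $U_+$ it does not return. So in the
remaining case it eventually stays in $C$, and the claim applies.

We use the allowed perturbation to make the stable and unstable
manifolds of all zeros in $S$ transverse. A connecting trajectory either
lies in one box, where it is already transverse, or meets the region
where we may perturb. Adding a term $g\,ds$ to $\alpha_0$ in a small
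flow box, where $s$ is the coordinate on $[0,1]$, changes the holonomy
by the contact isotopy with Hamiltonian $\pm g$. Such isotopies move a
given point in any direction, so the usual Kupka--Smale argument
applies.

Call the dimension of the stable manifold in $S$ the index of a zero. By
transversality the index increases strictly along connecting
trajectories. The stable manifold of a hyperbolic zero of a Liouville
field is isotropic. Hence positive zeros have index at most $m$, and
negative zeros have index at least $m$. We list first the positive
elements of $A$. Then come the zeros in $S$ by increasing index,
positive before negative. Last come the negative elements of $A$. A
trajectory in $S$ neither tends to a positive element of $A$ nor comes
from a negative one. So this list satisfies condition (1) of the
definition.

{\em Step 4: the normal directions.} By Proposition~\ref{thicken} we may
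assume that $q$ is exact near $A\cup S$. Let $p\in S$ be a zero. The
equivariant Darboux theorem identifies a chart at $p$, with the form
$d\beta$, with a neighborhood of the origin in
$(T_pS\times\nu,\ \sigma_S\oplus\sigma_\nu)$. There
$$
\beta=\beta|_S+\tfrac12\sigma_\nu(v,dv)+dH
$$
for an invariant function $H$ that vanishes on $S$. Replace $\beta$ by
$\beta-d(\chi H)$, where $\chi$ is an invariant cut-off function equal
to $1$ near $p$. The forms $d\beta$ and $\beta|_S$ do not change, and
the linear path between the two forms is admissible. Near $p$ the normal
component of $Z$ is now $\frac h2v$. Thus $p$ is hyperbolic in $B$, and
condition (2) of the definition holds.
\end{proof}

\subsection{Actions without fixed points}\label{sec:flex}

\begin{theorem}\label{flex}
Suppose the circle acts without fixed points on a closed connected
manifold $M$ of dimension $2n+1\geq3$. Then every invariant almost
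contact structure on $M$ is homotopic, through invariant almost contact
structures, to an invariant overtwisted contact structure.
\end{theorem}

\begin{proof}
Apply Proposition~\ref{extend} to the strata with nontrivial stabilizer,
in order of increasing dimension. We arrive at a formal structure $q$
that is exact near the singular set $A$ of $B$, with $A$ ordered.

Before treating the free part we insert a model. Take an open ball
$B_0\cong T^*\R^n$ with closure in $B\smallsetminus A$. We may assume
from the start that $\theta$ is closed over $B_0$. After a homotopy, $q$
equals $(\lambda,d\lambda,1,0)$ on a large ball in $T^*\R^n$, where
$\lambda$ is the canonical 1-form. Polar coordinates on $\R^n$ give
$$
T^*(\R^n\smallsetminus0)=T^*(0,\infty)\times T^*S^{n-1},\qquad
\lambda=\lambda_1+\lambda_2 .
$$
Identify the first factor with the oriented plane, with polar
coordinates $(r,\varphi)$, and put
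$$
\beta_1=r^2(1-r^2)\,d\varphi-r\,dr,\qquad P=\{r\leq1\}\times S^{n-1}.
$$
The form $\beta_1$ is admissible, with $h=2-4r^2$ and
$Z_1=r(1-r^2)\partial_r+\partial_\varphi$. Any two formal structures on
the oriented plane are homotopic. Taking the product of such a homotopy
with $(\lambda_2,d\lambda_2)$, we arrange that near $P$ the structure
$q$ is exact with $\beta=\beta_1+\lambda_2$. Its characteristic field is
a positive multiple of $Z_1+(2-4r^2)Y$, where $Y$ is the fiberwise
radial field of $T^*S^{n-1}$. Thus $\{r=0\}\times S^{n-1}$ is repelling
with $h>0$, and $\{r=1\}\times S^{n-1}$ is attracting with $h<0$. All
other trajectories in $P$ run from the first set to the second. Hence
$A\cup P$ is ordered.

Apply Proposition~\ref{extend} once more, to the complement of
$A\cup P$. Now $B$ is ordered. Propositions~\ref{convex} and
\ref{scale} give an invariant contact form $\beta+\epsilon u\theta$ in
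the required class.

It remains to check overtwistedness. Lift $B_0$ to a hypersurface in $M$
on which $\theta$ vanishes. Near $P$ the contact form induces
$\beta_1+\lambda_2$ on this hypersurface, and the induced form
determines the germ of the contact structure \cite{Gi,DG}. So near $P$
the structure is the product of $T^*S^{n-1}$ with a 3-dimensional germ
in which $\{r\le1\}$ is an overtwisted disk. For $n=1$ we are done.

For $n\geq2$ the set $P$ is a plastikstufe with spherical core, in the
terminology of \cite{MNPS}. It is small, that is, contained in a ball of
$M$. Its rotation class is the formal Legendrian class, in that ball, of
a leaf $(\text{arc})\times S^{n-1}$ relative to a punctured Legendrian
disk. Undoing the homotopy in the first factor deforms such a leaf,
through formal Legendrian annuli, to an annulus in the zero section
$\R^n$. So the rotation is trivial. A contact manifold containing a
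small plastikstufe with spherical core and trivial rotation is
overtwisted \cite[Theorem~1.1]{CMP}.
\end{proof}

\subsection{Spheres in the positive quotient}

For the rest of this section the action is semifree and preserves a
contact form $\alpha$, with moment map $f$. A component $F$ of the fixed
set is a contact submanifold, which we orient by its contact form
$\alpha_F$. Its symplectic normal bundle splits as
$\nu=\nu_+\oplus\nu_-$, where the circle acts on $\nu_\pm$ with weight
$\pm1$. The complex ranks $(a,b)$ of $\nu_+$ and $\nu_-$ are the
{\bf type} of $F$. Choose unitary connections on $\nu_\pm$. By the
equivariant contact neighborhood theorem we may rescale $\alpha$ so that
on a neighborhood $\{|v|<\epsilon\}$ of each $F$
$$
\alpha=\alpha_F+\tfrac12\omega_\nu(v,\nabla v),\qquad
f=\pi\bigl(|v_+|^2-|v_-|^2\bigr).
$$

On $\{f>0\}$ the action is free and $\alpha/f$ is a connection form. Its
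curvature is a symplectic form $\omega$, with integer periods, on the
{\bf positive quotient}
$$
R=\{f>0\}/S^1 .
$$
Equivalently, $R$ is the reduction of the symplectization
$SM=(M\times(0,\infty),\,d(\rho\alpha))$ at the level
$L=\{\rho f=1\}$. The function $\rho=1/f$ on $R$ is proper and bounded
below.

Near $F$ put $w=\sqrt\rho\,v$. Then
$\rho\alpha=\rho\alpha_F+\frac12\omega_\nu(w,\nabla w)$. So the part
$R_F$ of $R$ that lies near $F$ is the open subset
$\{|w|<\epsilon\sqrt\rho\}$ of a bundle over the symplectization $SF$.
The fiber of this bundle is the K\"ahler quotient
$$
Q_{a,b}=\bigl\{\pi(|w_+|^2-|w_-|^2)=1\bigr\}/S^1 ,
$$
the total space of $\mathcal O(-1)^{\oplus b}\to\CP^{a-1}$. By a
{\bf line over $F$} we mean a projective line in the zero section of one
of these fibers. Such lines exist when $a\geq2$. They have area $1$, and
$\rho$ is constant on each of them.

Choose a compatible almost complex structure on $SF$ that is invariant
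under the scaling of $\rho$. The sum of its horizontal lift and the
complex structure of $\nu$ is tamed by $d(\rho\alpha)$ on
$\{|w|<\epsilon\sqrt\rho\}$ if $\epsilon$ is small, because the
curvature of $\nu$ contributes a term of relative size $O(\epsilon^2)$.
After shrinking $\epsilon$, extend these structures to a tame structure
$\tilde J$ on $SM$ that is invariant under the circle and under scaling.
Tameness implies that $\tilde JX$ is transverse to $L$. Hence
$TL\cap\tilde J\,TL$ projects isomorphically to $TR$, and we get a tame
structure $J_0$ on $R$. The projections $R_F\to SF$ are
$J_0$-holomorphic, and their fibers carry the standard complex
structure.

\begin{lemma}\label{ends}
Let $J$ be a tame almost complex structure on $R$ that equals $J_0$
outside a compact set. There is a number $\rho_0$ such that every
$J$-holomorphic sphere of area $1$ that meets $\{\rho\geq\rho_0\}$ is a
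line over a fixed component.
\end{lemma}

\begin{proof}
Suppose that spheres of area $1$ which are not lines pass through points
$x_k=[y_k,\rho_k]$ with $\rho_k\to\infty$. We may assume that $y_k$
converges to a point $y\in M$, and then $f(y)=0$. We determine, after
passing to a subsequence, the smooth pointed limit of
$(R,\omega,J,x_k)$. There are three cases.

(i) The point $y$ is not fixed. Then $X(y)$ is a nonzero vector in
$\ker\alpha$, so $df=-\iota(X)d\alpha$ is nonzero at $y$. Scaling $SM$
by $1/\rho_k$ carries $L$ to the level $\{\rho f=1/\rho_k\}$. Near the
orbit of $(y,1)$ these levels converge smoothly to a regular level on
which the action is free. The quotients therefore converge smoothly near
a point. Scaling back up, we find that the pointed limit is $\R^{2n}$
with constant $\omega$ and $J$.

(ii) The point $y$ lies on a fixed component $F$, and the coordinate
$w_k$ of $x_k$ is bounded. As $\rho\to\infty$, the manifold $SF$ and the
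connection on $\nu$ become flat on balls of any fixed radius. The
pointed limit is $\C^{n+1-a-b}\times Q_{a,b}$.

(iii) The point $y$ lies on $F$ and $|w_k|\to\infty$. Here
$\rho_k/|w_k|^2\to\infty$. After scaling by $|w_k|^{-2}$, the ambient
spaces converge to $\C^{n+1-a-b}\times\C^{a+b}$. The points converge to
a point of the zero level with $|w|=1$, where the level is regular and
the action is free. As in (i), the pointed limit is $\R^{2n}$.

All these limits have bounded geometry. By the monotonicity inequality
for holomorphic curves, the $k$th sphere therefore lies in a ball about
$x_k$ whose radius is independent of $k$. In cases (i) and (iii) this
ball lies in a contractible set for large $k$, which is impossible for a
sphere of positive area. In case (ii) it lies in $R_F$. The projection
of the sphere to $SF$ is then holomorphic, and it is constant because
$SF$ is exact. The holomorphic map $w_+\otimes w_-$ on $Q_{a,b}$ is
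injective away from the zero section, so every compact curve in
$Q_{a,b}$ lies in the zero section. Since the area is $1$, the sphere is
a line. This is a contradiction.
\end{proof}

Let $\cM$ be the space of unparametrized $J$-holomorphic spheres of area
$1$ in $R$. Let $\cU\to\cM$ be the universal sphere and
$\ev\colon\cU\to R$ the evaluation map.

\begin{proposition}\label{moduli}
For a suitable $J$ as in Lemma~\ref{ends}, the space $\cM$ is a disjoint
union of oriented manifolds and $\ev$ is proper. For large $\rho_0$ the
spheres that meet $\{\rho>\rho_0\}$ form the union, over the fixed
components with $a\geq2$, of the manifolds
$$
\operatorname{Gr}_2(\nu_+)\times(\rho_0,\infty).
$$
Each of these is oriented by $SF$ and by the complex structure of the
Grassmannian, and has dimension $2n-6+2(a-b)$.
\end{proposition}

\begin{proof}
The periods of $\omega$ are integers. So a sphere of area $1$ is simple,
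and a sequence of such spheres cannot bubble. By Lemma~\ref{ends}, the
spheres that meet a given compact set stay in a compact set. Gromov
compactness now shows that $\ev$ is proper.

Along a line over $F$, the linearized Cauchy--Riemann operator of $J_0$
preserves the vertical subbundle. There it is the Dolbeault operator of
$\mathcal O(2)\oplus\mathcal O(1)^{\oplus(a-2)}\oplus
\mathcal O(-1)^{\oplus b}$. On the quotient bundle it is the Dolbeault
operator of a trivial bundle. Both are surjective, so the lines are
regular. Shrinking the off-diagonal term to zero deforms the operator,
through surjective operators, to a complex linear one. This gives the
statement about orientations.

Finally, perturb $J_0$ generically on a set $\{\rho<\rho_1\}$, where
$\rho_1$ exceeds the constant of Lemma~\ref{ends} for $J_0$. All simple
spheres that meet this set become regular \cite[\S3.2]{MS}. The
remaining spheres of area $1$ are lines. Now apply Lemma~\ref{ends} to
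the perturbed structure.
\end{proof}

\subsection{Actions with fixed points}

We call two fixed components {\bf equivalent} if every equivariant
complex line bundle on $M$ has the same weight along both. The
determinant of the contact distribution has weight $a-b$. So equivalent
components of the same dimension have the same type.

\begin{theorem}\label{rigid}
Suppose the circle acts semifreely on a closed connected manifold $M$
and preserves a contact form, with moment map $f$. Let $F$ be a fixed
component of type $(a,b)$ with $a\geq2$.
\begin{enumerate}
\item If $b=0$, then $f\geq0$ on all of $M$, the zero set of $f$ is the
fixed set, and every fixed component has type $(a,0)$.
\item Suppose $F$ has the largest dimension among the components that
are equivalent to it and have at least two positive weights. Let
$F_1,\dots,F_r$ be all the components that are equivalent to $F$ and
have the same dimension. Then
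$$
[F_1]+\dots+[F_r]=0\quad\text{in }H_*(M/S^1;\Q).
$$
\end{enumerate}
\end{theorem}

Reversing the action gives the corresponding statements for $b\geq2$.

\begin{proof}
Let $\kappa\in H^2(\cM;\Q)$ be the integral of $\ev^*[\omega]^2$ over
the fibers of $\cU\to\cM$. We use the same letter for its pullback to
$\cU$. On each Grassmannian of lines in Proposition~\ref{moduli},
$\kappa$ is the hyperplane class of the Pl\"ucker embedding.

(1) Let $\cU'$ be the union of the components of $\cU$ of dimension
$2n+2a-4$. Since $\ev\colon\cU'\to R$ is proper, the integral of
$\kappa^{a-2}$ over a regular fiber depends only on the component of
$R$. Over a point of $R_F$ with $\rho$ large, the fiber is the space
$\CP^{a-2}$ of lines through that point, and the integral is $1$. Hence
spheres from $\cU'$ pass through every point of the component $R_0$ of
$R$ that contains $R_F$.

By Lemma~\ref{ends}, every point of $R_0$ with $\rho$ large therefore
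lies on a line over a fixed component whose type $(a',b')$ satisfies
$a'-b'=a$. The lines over a component with $b'>0$ fill a nowhere dense
set. So the lines over the components of type $(a,0)$ already cover all
these points.

Let $M_0\subset M$ be the preimage of $R_0$. It is a component of
$\{f>0\}$, so $\rho\to\infty$ at its frontier. By the last paragraph,
each frontier point lies on a fixed component of type $(a,0)$. A
punctured tubular neighborhood of such a component is connected and has
$f>0$, so it lies in $M_0$. The closure of $M_0$ is thus open, and
equals $M$. This proves (1).

(2) An equivariant line bundle on $M$ descends to $R$. Its degree on a
line over a fixed component is, up to a universal sign, its weight along
that component. These degrees are locally constant on $\cM$. Take the
components of $\cU$ on which all the degrees, and the dimension, are
those of the lines over $F$. Cut them off at a large value of $\rho$. By
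Proposition~\ref{moduli} we get a compact oriented manifold $W$. Its
boundary is the union of the bundles $E_{F'}\to F'$ of pointed lines in
$\mathbb P(\nu_+)$. Here $F'$ runs over the components that are
equivalent to $F$ and have at least two positive weights.

Let $d=\dim F$ and $\eta\in H^d(M/S^1;\Q)$. Then
$$
\int_{\partial W}\ev^*\bigl(\eta\cup[\omega]\bigr)\cup\kappa^{2a-4}=0 .
$$
The map $\ev\colon E_{F'}\to M/S^1$ is homotopic to the projection onto
$F'$. So $E_{F'}$ contributes nothing if $\dim F'<d$. The other
components are $F_1,\dots,F_r$. Integration over the fiber shows that
$E_{F_i}$ contributes $c\int_{F_i}\eta$, where $c>0$ is the degree of
$\operatorname{Gr}_2(\C^a)$. Hence $\sum_i\int_{F_i}\eta=0$ for every
$\eta$.
\end{proof}

\begin{remark}
Part (1) is false for $a=1$. In Lerman's overtwisted spheres
\cite[\S3]{Le} a coordinate circle acts semifreely, and its moment map
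has a local minimum $0$ along the fixed circle but changes sign
elsewhere. For tori of dimension greater than two, statements of this
local-to-global kind come from the convexity theorems of Lerman
\cite{Le2} and of Chiang and Karshon \cite{CK}. Those theorems do not
apply to circles.
\end{remark}

\section{Applications}

We return to groups of contactomorphisms. Theorem~\ref{flex} determines
which circles without fixed points occur in the group of an overtwisted
manifold.

\begin{theorem}\label{group}
Let $(M,\xi)$ be a closed connected overtwisted contact manifold.
For a smooth circle action on $M$ without fixed points the following are
equivalent.
\begin{enumerate}
\item The action is conjugate, by a diffeomorphism isotopic to the
identity, to an action by contactomorphisms of $\xi$.
\item The action preserves an almost contact structure homotopic to
$\xi$.
\end{enumerate}
\end{theorem}

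\begin{proof}
Clearly (1) implies (2). Given (2), Theorem~\ref{flex} provides an
invariant overtwisted structure homotopic to $\xi$. By \cite{El,BEM} and
Gray's theorem, an isotopy of $M$ carries it to $\xi$.
\end{proof}

\begin{example}
Montgomery and Yang \cite{MY} constructed circle actions on homotopy
7-spheres that have no fixed points and an arbitrarily large finite
number of non-free orbits. A linear action of this kind has at most
four. All of these actions preserve contact structures.

To see this, orient $B$ and choose linear formal structures near its
singular points. This is possible because a cyclic subgroup of $SO(6)$
is conjugate into $U(3)$. Let $B'$ be the complement of small
neighborhoods of these points. The only nonzero homotopy group of
$SO(7)/U(3)$ below degree six is $\pi_2=\Z$. So the only obstruction to
extending the structure lies in $H^3(B',\partial B';\Z)=H_3(B';\Z)$. The
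preimage of $B'$ in the homotopy sphere is 4-connected, and hence
$H_3(B';\Z)=H_3(\CP^\infty;\Z)=0$. Now Theorem~\ref{flex} applies.
\end{example}

The next result shows that Theorems~\ref{flex} and \ref{group} both fail
when there are fixed points.

\begin{theorem}\label{none}
Let $Y$ be a closed connected almost contact manifold, for instance a
sphere of odd dimension at least one. Let the circle act on
$$
M=Y\times S^2\times S^2\times S^2
$$
trivially on $Y$ and by rotating the three spheres at unit speed. This
action preserves an almost contact structure. It preserves no contact
structure, co-orientable or not.
\end{theorem}

\begin{proof}
The almost contact structure is the product of the one on $Y$ with the
area forms of the spheres.

Suppose that a contact structure is invariant. Replacing $Y$ by a double
cover if necessary, we may assume that it is co-orientable, and hence
given by an invariant form. The action is semifree, and its fixed set
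consists of eight copies of $Y$. The weights of the tangent bundles of
the three spheres distinguish them, so no two are equivalent. Let $F$ be
one of them. Since $a+b=3$, we may assume that $a\geq2$ after reversing
the action. By Theorem~\ref{rigid}(2), $[F]=0$ in $H_*(M/S^1;\Q)$. But
the projection $M/S^1\to Y$ restricts to a diffeomorphism $F\to Y$. This
is a contradiction.
\end{proof}

\begin{remark}
In dimension five the conclusion of Theorem~\ref{flex} fails for the
diagonal rotation of $S^1\times S^2\times S^2$. For the product almost
contact structure there are fixed circles of types $(2,0)$, $(1,1)$ and
$(0,2)$. Types do not change under invariant homotopies. So by
Theorem~\ref{rigid}(1) this class contains no invariant contact
structure.
\end{remark}

\begin{remark}
We do not have a complete existence criterion for actions with fixed
points. Theorem~\ref{rigid} says nothing about components with at most
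one weight of each sign, and its proof uses semifreeness to exclude
bubbling. For a general action it can be applied to the components of
the fixed set of a maximal finite stabilizer, on which the quotient
circle acts semifreely or trivially.
\end{remark}

\begin{thebibliography}{MNPS}

\bibitem[BEM]{BEM} M. S. Borman, Y. Eliashberg and E. Murphy,
Existence and classification of overtwisted contact structures in all
dimensions, {\em Acta Math.} {\bf 215} (2015), 281--361.

\bibitem[Br]{Br} J. Breen, Morse--Smale characteristic foliations and
convexity in contact manifolds, {\em Proc. Amer. Math. Soc.} {\bf 149}
(2021), 3977--3989.

\bibitem[CMP]{CMP} R. Casals, E. Murphy and F. Presas, Geometric
criteria for overtwistedness, {\em J. Amer. Math. Soc.} {\bf 32} (2019),
563--604.

\bibitem[CK]{CK} R. Chiang and Y. Karshon, Convexity package for
momentum maps on contact manifolds, {\em Algebr. Geom. Topol.} {\bf 10}
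(2010), 925--977.

\bibitem[DG]{DG} F. Ding and H. Geiges, Contact structures on principal
circle bundles, {\em Bull. Lond. Math. Soc.} {\bf 44} (2012),
1189--1202.

\bibitem[El]{El} Y. Eliashberg, Classification of overtwisted contact
structures on 3-manifolds, {\em Invent. Math.} {\bf 98} (1989),
623--637.

\bibitem[EM]{EM} Y. Eliashberg and N. Mishachev, {\em Introduction to
the $h$-principle}, Grad. Stud. Math. 48, Amer. Math. Soc., 2002.

\bibitem[EP]{EP} Y. Eliashberg and D. Pancholi, Honda--Huang's work on
contact convexity revisited, in {\em Essays in geometry}, EMS Press,
2023; arXiv:2207.07185.

\bibitem[Gi]{Gi} E. Giroux, Convexit\'e en topologie de contact,
{\em Comment. Math. Helv.} {\bf 66} (1991), 637--677.

\bibitem[Gr]{Gr} M. Gromov, Pseudo holomorphic curves in symplectic
manifolds, {\em Invent. Math.} {\bf 82} (1985), 307--347.

\bibitem[HH]{HH} K. Honda and Y. Huang, Convex hypersurface theory in
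contact topology, arXiv:1907.06025.

\bibitem[KT]{KT} Y. Kamishima and T. Tsuboi, CR-structures on Seifert
manifolds, {\em Invent. Math.} {\bf 104} (1991), 149--163.

\bibitem[L1]{Le} E. Lerman, Contact cuts, {\em Israel J. Math.}
{\bf 124} (2001), 77--92.

\bibitem[L2]{Le2} E. Lerman, A convexity theorem for torus actions on
contact manifolds, {\em Illinois J. Math.} {\bf 46} (2002), 171--184.

\bibitem[Lu]{Lu} R. Lutz, Structures de contact sur les fibr\'es
principaux en cercles de dimension trois, {\em Ann. Inst. Fourier}
{\bf 27} (1977), no.~3, 1--15.

\bibitem[Mc]{Mc} D. McDuff, Symplectic manifolds with contact type
boundaries, {\em Invent. Math.} {\bf 103} (1991), 651--671.

\bibitem[MS]{MS} D. McDuff and D. Salamon, {\em $J$-holomorphic curves
and symplectic topology}, 2nd ed., Amer. Math. Soc., 2012.

\bibitem[MY]{MY} D. Montgomery and C. T. Yang, Differentiable
pseudo-free circle actions on homotopy seven spheres, in {\em Proc.
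Second Conference on Compact Transformation Groups, Part I}, Lecture
Notes in Math. 298, Springer, 1972, 41--101.

\bibitem[MNPS]{MNPS} E. Murphy, K. Niederkr\"uger, O. Plamenevskaya and
A. Stipsicz, Loose Legendrians and the plastikstufe, {\em Geom. Topol.}
{\bf 17} (2013), 1791--1814.

\end{thebibliography}

\end{document}
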